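# PL regularity of totally nonnegative flag varieties and their products in every Kac–Moody type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bao and He proved that the totally nonnegative flag varieties of a symmetrizable Kac–Moody group are regular CW complexes. We strengthen this in three ways. We remove symmetrizability. We replace $G/P$ by any product $G/P_1\times\dots\times G/P_n$ with its twisted positive structure. And we show that every cell closure is *semialgebraically* homeomorphic to a simplex. The proof uses no canonical bases, no shellability and no form of the Poincaré conjecture.

## 1. Introduction

Let $A$ be a generalized Cartan matrix with finite index set $I$, and let $G$ be the group of real points of the split minimal Kac–Moody group of $A$. We use the usual notation $T$, $B=TU^+$, $B^-=TU^-$, $W$, $P_K$, $W_K$, $W^K$. We write $x_s(t)$ and $y_s(t)$ for the root subgroups of a simple reflection $s$, and $*$ for the Demazure product. The monoid $U^-_{\ge0}$ is generated by the $y_s(t)$ with $t\ge0$. It is the union of Lusztig's cells $U^-_{w,>0}$.

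### Previous results

In finite type, Hersh [Her] proved that the link of the identity in $\overline{U^-_{w,>0}}$ is a regular CW complex. Galashin, Karp and Lam [GKL] proved the same for $(G/P_K)_{\ge0}$. Bao and He [BH1, Theorem D] extended both results to symmetrizable $A$, and proved regularity for totally nonnegative $J$-Richardson varieties. They gave a second proof for $G/P_K$ in [BH3].

For twisted products of $n$ full flag varieties, Bao and He [BH2] proved that cell closures are topological manifolds with boundary. They obtained regularity for $n=2$ and for braid varieties. He and Xie proved regularity for twisted flag varieties and $G/B\times G/B^-$ [HX1], and for the wonderful compactification [HX2].

All these theorems assume that $A$ is symmetrizable, and their conclusions are topological. The Kac–Moody results rest on [BH4], which uses canonical bases.

### New results

Call a partition of a space into semialgebraic cells **PL regular** if the following holds for each cell $C$: the closure $\overline C$ is a finite union of cells, and there is a semialgebraic homeomorphism from a closed simplex onto $\overline C$ taking the interior to $C$.

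This is strictly stronger than regularity. It implies that every semialgebraic triangulation of $\overline C$ is a combinatorial ball. In contrast, the cone over the double suspension of the Poincaré homology sphere is homeomorphic to a ball, but not semialgebraically.

Fix $K_1,\dots,K_n\subset I$. Put $P_l=P_{K_l}$ and $Z=G/P_1\times\dots\times G/P_n$, and define
$$Z_{\ge0}=\overline{\{(g_1P_1,\ g_1g_2P_2,\ \dots,\ g_1\cdots g_nP_n): g_l\in U^-_{\ge0}\}}.$$
Given $p\in Z$, put $h_0=1$. Choose successively $w_l\in W^{K_l}$ and $h_l\in h_{l-1}B\dot w_lB$ with $h_lP_l=p_l$. The elements $w_l$ and the cosets $h_lB$ are uniquely determined by $p$. Define $v$ by $h_n\in B^-\dot vB$. We call $(v,\mathbf w)=(v,w_1,\dots,w_n)$ the *type* of $p$. Let $Z_{v,\mathbf w}$ be the set of points of $Z_{\ge0}$ of this type.

For $n=1$ these are the totally positive projected Richardson varieties. When all $K_l$ are empty they are the strata of [BH2].

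**Theorem 1.** *Let $A$ be any generalized Cartan matrix.*

1. *For all $n$ and all $K_1,\dots,K_n$, the set $Z_{v,\mathbf w}$ is nonempty if and only if $v\le w_1*\dots*w_n$. It then has dimension $\sum\ell(w_l)-\ell(v)$. These sets form a PL regular partition of $Z_{\ge0}$.*
2. *For $w\ne e$, the link of the identity in $\overline{U^-_{w,>0}}$ is PL regular, and is the closure of one cell of dimension $\ell(w)-1$.*
3. *If $A$ is symmetrizable, the totally nonnegative $J$-Richardson varieties of [BH1] are PL regular.*

Thus each of the three parts of [BH1, Theorem D] is strengthened. To my knowledge, the following are new:

- the semialgebraic conclusion, already for the Grassmannian;
- regularity of the whole space for $n\ge3$, and for products with parabolic factors, already in finite type and in the topological sense;
- the non-symmetrizable case, for which we also prove the parametrizations, closure relations and product structure (§4).

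Parts 1 and 2 are proved without using [BH1]–[BH4]. Part 3 takes the product structure of [BH1] as input, and I have not removed symmetrizability there. In §7 the method also gives PL regularity of the wonderful compactification, and the regularity of fibers conjectured by Davis, Hersh and Miller [DHM].

## 2. Recognizing semialgebraic balls

In this section all sets and maps are semialgebraic, and all maps are continuous. Throughout the paper, $\cong$ denotes semialgebraic homeomorphism, and a *ball* is a set $\cong$ a closed simplex. We use four standard results.

**(T1)** If $M$ is compact and $\varphi:M\to\mathbb R$ is a map, then $M$ has a semialgebraic triangulation in which $\varphi$ is affine on each simplex [Cos, Ch. 4].

**(T2)** Semialgebraically homeomorphic compact polyhedra are PL homeomorphic [SY].

**(T3)** Let $M$ be locally compact. The link $\operatorname{lk}(x,M)$ is the intersection of $M$ with a small sphere about $x$. Up to $\cong$, it is an invariant of the semialgebraic germ $(M,x)$, and $x$ has a neighborhood $\cong$ the cone over it [BCR, §9.3], [CK].

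**(T4)** Links in a PL manifold are PL spheres or balls, and the boundary has a PL collar. A regular neighborhood of a collapsible polyhedron in a PL manifold is a PL ball (Whitehead). The closure of the complement of a PL $d$-ball in a PL $d$-sphere is a PL ball (Newman). See [RS, Ch. 2–3].

A *manifold* will mean a set that is locally $\cong$ an open subset of a closed half-space. Equivalently, the link of each point is $\cong$ a sphere (at interior points) or a ball (at boundary points) of the appropriate dimension. By (T2) and (T3), every semialgebraic triangulation of a compact manifold is a PL manifold. A set is *collapsible* if it is $\cong$ a collapsible polyhedron.

**Lemma 2.1.** *If $M\times\mathbb R^k$ is a manifold, so is $M$.*

*Proof.* We may assume $k=1$. Triangulate $L=\operatorname{lk}(x,M)$. The link of $(x,0)$ is the suspension of $L$, which is therefore a PL sphere or ball by (T2). Since $L$ is the link of a suspension point, it too is a PL sphere or ball. ∎

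**Lemma 2.2.** *A compact manifold $M$ with $\operatorname{int}M\cong\mathbb R^d$ is a ball.*

*Proof.* Assume $d\ge1$. Triangulate $M$, and form $\widehat M$ by attaching a cone over $\partial M$ with apex $o$. A collar gives $\widehat M\setminus\{o\}\cong\operatorname{int}M\cong\mathbb R^d$. This extends to a homeomorphism $\widehat M\to S^d$ of one-point compactifications. The extension is semialgebraic, since its graph has only gained one point.

By (T2), $\widehat M$ is a PL sphere. Hence $\partial M$, the link of $o$, is a PL sphere, and the attached cone is a PL ball. By Newman's theorem, $M$ is a PL ball. ∎

The next lemma is a semialgebraic analogue of a theorem of Cohen [Coh] on simplicial maps.

**Lemma 2.3.** *Let $M$ be a $d$-ball and $f:M\to N$ a surjection. Suppose that each fiber is either a single interior point or a collapsible subset of $\partial M$. Then $N$ is a $d$-ball with interior $f(\operatorname{int}M)$.*

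*Proof.* We use induction on $d$; the case $d=0$ is trivial. The map $f$ is closed, and $\operatorname{int}M$ is a union of one-point fibers. So $f(\operatorname{int}M)$ is open in $N$ and is $\cong\mathbb R^d$.

Let $x\in f(\partial M)$ and apply (T1) to $\varphi=|f-x|$. For small $\varepsilon$, the set $R=\varphi^{-1}[0,\varepsilon]$ is a regular neighborhood of $f^{-1}(x)$ in $M$. Likewise $R\cap\partial M$ is a regular neighborhood of $f^{-1}(x)$ in $\partial M$. By (T2) and Whitehead's theorem, these are PL balls of dimensions $d$ and $d-1$.

The level set $M'=\varphi^{-1}(\varepsilon)$ is the closure of $\partial R\setminus\partial M$. By Newman's theorem it is a $(d-1)$-ball, with boundary $M'\cap\partial M$. The fibers of the surjection $M'\to\operatorname{lk}(x,N)$ are fibers of $f$. By induction, $\operatorname{lk}(x,N)$ is a $(d-1)$-ball.

Thus $N$ is a manifold with interior $f(\operatorname{int}M)$, and Lemma 2.2 applies. ∎

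The following proposition refines [BH1, Theorem 4.1]. Let $Q$ be a finite graded poset with rank function $\ell$, and let $X=\bigsqcup_{a\le b\text{ in }Q}Y_{a,b}$ be compact. Put
$$X_u=\bigsqcup_{a\le u\le b}Y_{a,b},\qquad X_u^-=\bigsqcup_{a\le u}Y_{a,u},\qquad X_u^+=\bigsqcup_{u\le b}Y_{u,b}.$$

**Proposition 2.4.** *Assume the following.*

1. *$Y_{a,b}$ is homeomorphic to $\mathbb R^{\ell(b)-\ell(a)}$, not necessarily semialgebraically, and $\overline{Y_{a,b}}=\bigsqcup_{a\le a'\le b'\le b}Y_{a',b'}$.*
2. *For each $u$ there is a map $c_u:X_u\cong X_u^-\times X_u^+$ taking $Y_{a,b}$ onto $Y_{a,u}\times Y_{u,b}$.*
3. *For each $u$ there is an action $\vartheta_u$ of $\mathbb R_{>0}$ on $X$ that preserves the strata and commutes with every $c_{u'}$. Some closed embedding $X_u\subset\mathbb R^m$ takes $Y_{u,u}$ to $0$ and $\vartheta_u(t)$ to $\operatorname{diag}(t^{k_1},\dots,t^{k_m})$, with positive integers $k_i$.*

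*Then $X$ is PL regular. For $v<w$, the link $\Lambda_{v,w}$ of the point $Y_{v,v}$ in $\overline{Y_{v,w}}$ is PL regular, and is the closure of a single cell.*

*Proof.* Put $M=\overline{Y_{v,w}}$ and use induction on $d=\ell(w)-\ell(v)$. Assume $d\ge1$. By (1), each $X_u$ is open in $X$, and $Y_{v,w}$ is open in $M$.

Every nonzero $\vartheta_v$-orbit in $X_v$ meets each sphere about $0$ exactly once. So we may take $\Lambda=\Lambda_{v,w}$ to be the intersection of $M\cap X_v$ with the unit sphere. Then
$$(M\cap X_v)\setminus Y_{v,v}\cong\Lambda\times\mathbb R_{>0},\tag{2.1}$$
compatibly with the strata.

Choose $u\le w$ covering $v$. The set $Y_{v,u}$ is connected and one-dimensional, so it is a single free orbit. By (2) and induction, $Y_{v,w}\cong Y_{v,u}\times Y_{u,w}\cong\mathbb R^d$. Both $\Lambda\cap Y_{v,w}$ and $\{\mathrm{pt}\}\times Y_{u,w}$ are global slices for $\vartheta_v$ on this set. Hence $\Lambda\cap Y_{v,w}\cong\mathbb R^{d-1}$.

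For any $u$ with $v<u<w$ we have
$$M\cap X_u\cong(\overline{Y_{v,u}}\cap X_u)\times(\overline{Y_{u,w}}\cap X_u).$$
By induction this is a manifold with interior $Y_{v,w}$. These open sets, together with $Y_{v,w}$, cover all of $M$ except the two points $Y_{v,v}$ and $Y_{w,w}$.

By (2.1) and Lemma 2.1, $\Lambda$ is therefore a compact manifold with interior $\Lambda\cap Y_{v,w}$. It is a ball by Lemma 2.2. Reversing the order of $Q$ shows that the link of $Y_{w,w}$ is also a ball. So $M$ is a manifold with interior $Y_{v,w}$, and it is a ball by Lemma 2.2.

Finally, the closure of the stratum $\Lambda\cap Y_{v,b}$ is the ball $\Lambda_{v,b}$, which is a union of strata. ∎

## 3. Standard facts on Kac–Moody groups

References for this section are [Ku, Ch. V–VII] and [Ma], which treat arbitrary $A$. Flag varieties depend only on $A$, so we take $G$ simply connected with linearly independent simple roots.

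Let $V$ be a real integrable highest weight module with highest vector $\eta$ of weight $\lambda$. Put $K=\{i:\langle\lambda,\alpha_i^\vee\rangle=0\}$. Then $gP_K\mapsto[g\eta]$ embeds $G/P_K$ in $\mathbb P(V)$. Each Schubert variety is the image of a product of copies of $SO_2$. So it is compact and semialgebraic, and up to $\cong$ it does not depend on $V$. We give $G/P_K$ the direct limit topology. Maps are called continuous or semialgebraic if they are so on Schubert varieties.

In $G/B$, with $\lambda$ regular, put
$$C_w=B\dot wB/B,\quad C^v=B^-\dot vB/B,\quad R_{v,w}=C^v\cap C_w,\quad O_u=\dot uU^-B/B.$$
The open set $O_u$ consists of the points whose component of weight $u\lambda$ is nonzero. It contains $C_u$ and $C^u$. Choose a cocharacter $\mu$ that is positive on the simple roots. In the affine chart containing $O_u$, the action $\vartheta_u(t)=(u\mu)(t)^{-1}$ is diagonal with positive exponents, and it contracts $O_u$ to $\dot uB$.

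We set $\dot s=x_s(-1)y_s(1)x_s(-1)$. A computation in $SL_2$ gives
$$y_s(t)=x_s(1/t)\,\dot s\,x_s(t)\,\alpha_s^\vee(t)\qquad(t\ne0).\tag{3.1}$$

**(F1) Bruhat cells.** The set $R_{v,w}$ is empty unless $v\le w$. If $sw<w$, then $(c,q)\mapsto x_s(c)\dot sq$ is an isomorphism $\mathbb R\times C_{sw}\to C_w$. If $w=w_1\cdots w_k$ with lengths adding and $g_j\in B\dot w_jB$, then $g_1\cdots g_kB$ lies in $C_w$ and determines all the cosets $g_1\cdots g_jB$. The set $\bigsqcup_{w\in W^K}C_w$ maps bijectively onto $G/P_K$.

**(F2) Product charts** (Kazhdan–Lusztig; see [KWY]). There is a $T$-equivariant semialgebraic homeomorphism $c_u:O_u\to C_u\times C^u$ that takes $R_{v,w}\cap O_u$ onto $R_{v,u}\times R_{u,w}$. It sends $p\in C_u$ to $(p,\dot uB)$ and $p\in C^u$ to $(\dot uB,p)$.

We recall why symmetrizability is not needed here. Put $U_u^\pm=U^\pm\cap\dot uU^-\dot u^{-1}$. Write $p=g\dot uB$ with $g=g_+g_-=h_-h_+$, where $g_\pm,h_\pm\in U_u^\pm$. Then $c_u(p)=(h_+\dot uB,\,g_+^{-1}p)$. The inverse is found by factoring $h_+g_-^{-1}=h_-^{-1}g_+$.

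Take $V$ irreducible. The map $\xi\mapsto\xi\eta$ is injective on $\mathfrak n^-$, by [Kac, Lemma 1.5] and induction on height. So $\log(\dot u^{-1}g\dot u)$ can be recovered from $p$ by polynomial formulas, one height at a time. The factors $g_+$ and $h_+$ lie in a finite-dimensional group and depend on only finitely many heights. Hence $c_u$ and its inverse are polynomial in the affine charts.

**(F3) Rank one.** Let $a<sa$. The set $C^a\cup C^{sa}$ is stable under the $SL_2$ attached to $s$. There is a continuous map $\rho:C^a\cup C^{sa}\to\mathbb R\cup\{\infty\}$ such that
$$\rho(q)=\infty\iff q\in C^{sa},\qquad \rho(q)\ne0\iff q\in O_{sa},$$
$$\rho(x_s(t)q)^{-1}=\rho(q)^{-1}+t,\qquad\rho(\dot sq)=-\rho(q)^{-1}.$$

Indeed, $U^-=U^-_s\,y_s(\mathbb R)$, and $SL_2$ normalizes $U_s^-$. So $q=ng\dot aB$ with $n\in U_s^-$ and $g\in SL_2$, and we put $\rho(q)=g_{21}/g_{11}$. The part of $ng\dot a\eta$ with weights in $a\lambda+\mathbb Z\alpha_s$ is $g\dot a\eta$. Since $\dot a\eta$ is a highest vector of positive weight for $SL_2$, all the assertions follow.

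**(F4) Lusztig's cells** [Lu, §2]. For a reduced word of $w$, the set $U^-_{w,>0}=y_{s_1}(\mathbb R_{>0})\cdots y_{s_m}(\mathbb R_{>0})$ does not depend on the word. This uses only braid moves, which take place in rank two subgroups of finite type.

Put $E_w=U^-_{w,>0}B/B\subset R_{e,w}$ and $N_w=\overline{E_w}$. Then $N_u\subset N_w$ for $u\le w$, and $y_s(t)N_w\subset N_{s*w}$ for $t\ge0$. Moreover $N_w$ is stable under the identity component $T_{>0}$ of $T$, and under $x_s(a)$ for $a\ge0$. For the last claim, $x_s$ commutes with $y_{s'}$ when $s'\ne s$, and
$$x_s(a)y_s(t)=y_s\big(\tfrac t{1+at}\big)\,\alpha_s^\vee(1+at)\,x_s\big(\tfrac a{1+at}\big).$$

**(F5) Division in $(W,*)$.** By the lifting property of the Bruhat order [BB, §2.2], there are elements $v/z$ and $u\backslash v$, both monotone in $v$, such that
$$v/z\le u\iff v\le u*z\iff u\backslash v\le z.$$
They are computed by the rules
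$$v/s=\min(v,vs),\quad s\backslash v=\min(v,sv),\quad v/(z*z')=(v/z')/z,\quad(u*u')\backslash v=u'\backslash(u\backslash v).$$
If $r=u\backslash v$, then $\ell(ur)=\ell(u)+\ell(r)$. Indeed, $u*r=ur'$ with lengths adding for some $r'\le r$, and the minimality of $r$ forces $r'=r$.

## 4. The full flag variety

Define $Y_{v,w}=N_w\cap R_{v,w}$. The proof of (b) below follows [BH1, Lemma 5.1]. The proof of (c) replaces the use of canonical bases.

**Proposition 4.1.** *Let $v\le w$.*

*(a) $Y_{v,w}$ is a connected component of $R_{v,w}$. In particular it is nonempty.*

*(b) $Y_{v,w}\subset O_u$ whenever $v\le u\le w$.*

*(c) Suppose $sw<w$. If $v\le sw$, then $Y_{v,w}=y_s(\mathbb R_{>0})Y_{v,sw}$. Otherwise $Y_{v,w}=\dot sY_{sv,sw}$.*

*Proof.* We use induction on $\ell(w)$; the case $w=e$ is trivial. Let $w'=sw<w$.

*The sign of $\rho$.* Let $a\le w'$ with $a<sa$.

Suppose first that $sa\le w'$. By (b) for $w'$, the function $\rho$ is finite and nonzero on $Y_{a,w'}$. By (a) it has constant sign there. For $q\in Y_{a,w'}$ and large $t$, the point $x_s(t)q$ lies in $Y_{a,w'}$ and has $\rho>0$. So $\rho$ takes values in $(0,\infty]$ on $Y_{a,w'}\cup Y_{sa,w'}$. For $q$ in this union and $t\ll0$ we have $\rho(x_s(t)q)<0$, and therefore $x_s(t)q\notin N_{w'}$.

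Suppose now that $sa\not\le w'$. Then $\rho=0$ on $R_{a,w'}$, since otherwise $x_s(-1/\rho(q))q$ would lie in the empty set $R_{sa,w'}$. So $R_{a,w'}$ is stable under $x_s(\mathbb R)$, and hence so is its component $Y_{a,w'}$. Also $\dot sY_{a,w'}\subset C^{sa}$.

The two cases together give
$$x_s(t)Y_{b,w'}\subset Y_{s\backslash b,\,w'}\qquad(t>0,\ b\le w'),\tag{4.1}$$
$$H:=\{q\in C_{w'}:x_s(\mathbb R)q\subset N_{w'}\}=\bigsqcup_{a\le w',\ sa\not\le w'}Y_{a,w'}.\tag{4.2}$$

*Proof of (c).* We claim that
$$N_w\cap C_w=y_s(\mathbb R_{>0})(N_{w'}\cap C_{w'})\ \cup\ \dot sH.\tag{4.3}$$
Let $p=x_s(c)\dot sq\in C_w$ be a limit of points $y_s(t_k)q_k$, with $t_k>0$ and $q_k\in E_{w'}$. By (3.1) and (F1),
$$1/t_k\to c\quad\text{and}\quad x_s(t_k)\alpha_s^\vee(t_k)q_k\to q.$$
If $c>0$, then $q_k$ converges in $C_{w'}$, and $p$ lies in the first set of (4.3). If $c=0$, then $t_k\to\infty$. For every real $\tau$, (F4) then gives
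$$x_s(\tau)q=\lim x_s(\tau+t_k)\alpha_s^\vee(t_k)q_k\in N_{w'},$$
so $q\in H$.

Conversely, the first set lies in $N_w\cap C_w$ by (F4) and (3.1). For $q\in H$ and $t>0$ we have
$$x_s(1/t)\dot sq=y_s(t)\alpha_s^\vee(1/t)x_s(-t)q\in N_w.$$
Letting $t\to\infty$ gives $\dot sq\in N_w$. This proves (4.3).

Now intersect (4.3) with $C^v$ and use (4.2). If $v\not\le w'$, the lifting property gives $sv<v$ and $sv\le w'$. This yields (c).

*Proof of (a).* The set $Y_{v,w}$ is closed in $R_{v,w}$, and by (c) it is nonempty and connected. It remains to show that it is open.

By (3.1), the points of $R_{v,w}$ with $c\ne0$ are the points $y_s(t)q'$ with $t\ne0$ and $q'\in R_{v,w'}$. The pair $(t,q')$ depends continuously on the point. If $v\le w'$, openness follows by induction. If $v\not\le w'$, there are no points with $c\neq0$. Then $R_{v,w}\subset\dot sR_{sv,w'}$ by (F3), and openness again follows by induction.

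*Proof of (b).* Suppose $v\not\le w'$. Then $u\not\le w'$, so $su<u$ and $sv\le su\le w'$. Hence $Y_{v,w}\subset\dot sO_{su}=O_u$.

Suppose $v\le w'$, and let $p=y_s(t)q'$ with $t>0$ and $q'\in Y_{v,w'}$. If $su>u$, then $u\le w'$, so $q'\in O_u$; and $y_s(t)$ preserves $O_u$. If $su<u$, then $s\backslash v\le su\le w'$. By (4.1) and induction, $x_s(t)\alpha_s^\vee(t)q'\in O_{su}$. So (3.1) gives $p\in x_s(1/t)O_u=O_u$. ∎

The next deduction follows [BH1, §3].

**Proposition 4.2.** *For $v\le u\le w$ we have $c_u(Y_{v,w})=Y_{v,u}\times Y_{u,w}$. Moreover $\overline{Y_{v,w}}=\bigsqcup_{v\le a\le b\le w}Y_{a,b}$.*

*Proof.* By Proposition 4.1 and (F2), $c_u(Y_{v,w})=Y'\times Y''$, where $Y'$ and $Y''$ are components of $R_{v,u}$ and $R_{u,w}$. Both are stable under $\vartheta_u$, so both have $\dot uB$ in their closure. Hence
$$Y',Y''\subset\overline{Y_{v,w}}\subset N_w,\qquad\overline{Y_{v,w}}\cap C_u=\overline{Y'}\cap C_u.$$
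In particular $Y''=Y_{u,w}$.

Take first $v=e$, so that $Y_{e,w}=E_w$ by Proposition 4.1(c). Then $E_u\subset N_w\cap R_{e,u}=Y'$. Thus $Y'=E_u$ and $N_w\cap C_u=N_u\cap C_u$. For general $v$, this last equality gives $Y'\subset Y_{v,u}$, and so $Y'=Y_{v,u}$.

Applying the inclusions $Y_{v,u},Y_{u,w}\subset\overline{Y_{v,w}}$ twice gives $Y_{a,b}\subset\overline{Y_{v,w}}$ for $v\le a\le b\le w$. Conversely, a point of $\overline{Y_{v,w}}$ lies in $N_w\cap R_{a,b}=Y_{a,b}$ for some $a\le b\le w$. The open set $O_a$ then meets $R_{v,w}$, so $v\le a$ by (F2). ∎

We next recover the parametrization of Marsh and Rietsch [MR]. Let $\mathbf s=(s_1,\dots,s_m)$ be any word, and let $v\le s_1*\dots*s_m$. Put $v_m=v$ and $v_{j-1}=v_j/s_j$, so that $v_0=e$. Let $\Gamma(v,\mathbf s)\cong\mathbb R_{>0}^{m-\ell(v)}$ be the set of tuples $(\gamma_1,\dots,\gamma_m)$ with
$$\gamma_j\in y_{s_j}(\mathbb R_{>0})\ \text{ if }v_j=v_{j-1},\qquad\gamma_j=\dot s_j\ \text{ otherwise.}$$
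Since $v_{j-1}s_j>v_{j-1}$, induction on $j$ gives
$$\gamma_1\cdots\gamma_j\in U^-\dot v_j.\tag{4.4}$$

**Lemma 4.3.** *If $\mathbf s$ is a reduced word of $w$ and $0\le k\le m$, then*
$$Y_{v,w}=\{\gamma_1\cdots\gamma_k:\gamma\in\Gamma(v,\mathbf s)\}\cdot Y_{v_k^{-1}v,\ s_{k+1}\cdots s_m}.$$
*In particular, $\gamma\mapsto\gamma_1\cdots\gamma_mB$ gives $\Gamma(v,\mathbf s)\cong Y_{v,w}$.*

*Proof.* Let $k\geq1$ and put $z=s_{k+1}\cdots s_m$. By Proposition 4.1(c) and induction on $k$, it suffices to show that $v_{k-1}^{-1}v\le z$ if and only if $v_k=v_{k-1}$.

If $v_k=v_{k-1}$, this holds by the subword property. Conversely, if $v_{k-1}^{-1}v\le z$, then $v\le v_{k-1}*z$. So $v_k=v/z\le v_{k-1}$, and equality holds.

The parameters are recovered continuously from the point by (3.1) and (F1). ∎

All hypotheses of Proposition 2.4 now hold for $X=N_w$ and $Q=[e,w]$, with $X_u=N_w\cap O_u$. Therefore **the cells $Y_{v,w}$ form a PL regular partition**. The closure of $U^-_{w,>0}$ in $U^-$ is identified with $N_w\cap O_e$, and its link at the identity is $\Lambda_{e,w}$. This proves Theorem 1(2).

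## 5. Partial flag varieties

Let $\pi:G/B\to G/P_K$ be the projection. For $w\in W^K$ and $v\le w$, put $\Pi_{v,w}=\pi(Y_{v,w})$. These sets are disjoint by (F1).

We apply Lemma 2.3 to $\pi$. The idea of studying its fibers through acyclic matchings is from [BH3]. The matching below is in the spirit of [RW] and [Jo].

We use the following fact: a finite PL regular complex is collapsible if its face poset has an acyclic matching whose only unmatched cell is a vertex. To see this, cone cell by cell to identify the complex semialgebraically with the order complex of its face poset. The closed cells become PL balls by (T2). The matching gives a sequence of removals of a cell together with a free facet [Ko, Theorem 11.13]. Each removal is a PL collapse by Newman's theorem.

**Proposition 5.1.** *$\overline{\Pi_{v,w}}$ is a ball with interior $\Pi_{v,w}$. It is a union of cells $\Pi_{a,b}$ with $b\le w$.*

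*Proof.* Put $M=\overline{Y_{v,w}}$, so that $\pi(M)=\overline{\Pi_{v,w}}$.

*The fibers.* Write a cell of $M$ as $Y_{c,bz}$ with $b\in W^K$ and $z\in W_K$, and put $a=c/z$. Fix a reduced word of $b$, and let $G_{a,b}$ be the set of products $\gamma_1\gamma_2\cdots$ that parametrize $Y_{a,b}$. Lemma 4.3 gives
$$Y_{c,bz}=G_{a,b}\cdot Y_{a^{-1}c,\,z},\qquad Y_{a^{-1}c,\,z}\subset P_K/B.$$
Thus $\pi(Y_{c,bz})=\Pi_{a,b}$, which proves the second assertion.

Fix a point of $\Pi_{a,b}\subset\pi(M)$. It equals $gP_K$ for a unique $g\in G_{a,b}$. Its fiber in $M$ is $gF$, where
$$F=\bigsqcup_{z\in W_K,\ bz\le w}\ \bigsqcup_{c\in S_z}Y_{a^{-1}c,\,z},\qquad S_z=\{c\ge v:c/z=a\}.$$
Here $c\le bz$ is automatic, because $a\le b$. The set $F$ is closed, so it is a finite PL regular complex.

If $(a,b)=(v,w)$, the fiber is one interior point of $M$. Otherwise it lies in $\partial M$. By Lemma 2.3, it suffices to show that $F$ is collapsible.

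*The matching.* Fix $z$ and a reduced word $s_1\cdots s_k$ of $z$. For $c\in S_z$ and $0\le j\le k$, put
$$z_j=s_{j+1}\cdots s_k,\qquad c_j=c/z_j,\qquad r_j=c_j\backslash v.$$
Then $c_0=a$, $c_{j-1}<c_{j-1}s_j$, and $c_j\in\{c_{j-1},c_{j-1}s_j\}$. Hence
$$r_j\in\{r_{j-1},\ s_j\backslash r_{j-1}\}.\tag{5.1}$$
Since $c\ge v$, we have $r_k=e=z_k$. Define the *index* of $c$ to be the least $j$ with $r_j=z_j$.

For this $j$ we have $c=c_jz_j$. Indeed, $c=c_jz'$ with lengths adding for some $z'\le z_j$, and $v\le c$ forces $z'\ge r_j=z_j$.

The index is $0$ exactly when $z=a\backslash v$. In that case $S_z=\{az\}$, and the corresponding cell is the vertex $Y_{z,z}$. This vertex lies in $F$, because $F$ is nonempty and $S_{z'}\ne\emptyset$ implies $a\backslash v\le z'$. We leave it unmatched.

Suppose the index is $j\ge1$. By (5.1), $r_{j-1}$ is $z_j$ or $s_jz_j=z_{j-1}$. By minimality of $j$ it is $z_j$. Therefore
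$$c_{j-1}\backslash v=(c_{j-1}s_j)\backslash v=z_j.$$
By (F5), lengths add in both of the products
$$c^-=c_{j-1}\cdot z_j,\qquad c^+=(c_{j-1}s_j)\cdot z_j,$$
and both products are $\ge v$. They have the same $c_0,\dots,c_{j-1}$ as $c$. So both lie in $S_z$ and have index $j$, and $c$ is one of them. We match $c^-$ with $c^+$. By the subword property and Proposition 4.2, the cell of $c^+$ is a facet of the cell of $c^-$.

*Acyclicity.* Consider a cycle in the Hasse diagram that goes up along matched edges and down along unmatched ones. Upward steps preserve $z$, and downward steps weakly decrease it. So $z$ is constant on the cycle. Downward steps then increase $a^{-1}c$, hence increase $c=a*(a^{-1}c)$, and so weakly increase every $c_i$.

Let $j$ be the least index of a matched edge in the cycle. All upward steps preserve $c_{j-1}$, so $c_{j-1}$ is constant on the cycle. Thus $r_{j-1}=z_j$ throughout, and $r_j=z_j$ by (5.1). Every matched edge in the cycle therefore has index $j$, and is the edge $\{c_{j-1}z_j,\ c_{j-1}s_jz_j\}$. But a cycle must use at least two different matched edges. So the matching is acyclic, and $F$ is collapsible. ∎

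## 6. Products: proof of Theorem 1(1)

We adapt the thickening construction of [BH2], letting each new node commute with a parabolic subgroup.

Add nodes $\infty_1,\dots,\infty_{n-1}$ to $I$. Set $a_{i,\infty_l}=a_{\infty_l,i}=0$ for $i\in K_l$, and let all other new off-diagonal entries be $-2$. Let $\tilde G$ and $\tilde W$ be the resulting group and Weyl group. Write $\tau_l$, $e_l$, $f_l$ and $y_{\tau_l}$ for the reflection, Chevalley generators and negative root subgroup of $\infty_l$. We replace $G$ by the Levi subgroup of $\tilde G$ of type $I$, which does not change $Z$.

Let $\tilde P\subset\tilde G$ be the parabolic subgroup of type $K_n$, and embed $\tilde G/\tilde P$ in $\mathbb P(\tilde V)$ as in §3. Denote the cells of §5 in $\tilde G/\tilde P$ by $\tilde\Pi_{a,b}$. Grade $\tilde V$ by $\mathbb N^{n-1}$, so that $\eta$ has degree $0$, the group $G$ preserves degrees, and $f_l$ has degree $\epsilon_l$, the $l$-th basis vector. The degree $0$ part $V$ is a highest weight $G$-module, and $G/P_n\subset\mathbb P(V)$.

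**Step 1: words.** For $\mathbf w\in\prod W^{K_l}$, put
$$\theta(\mathbf w)=w_1\tau_1w_2\cdots\tau_{n-1}w_n.$$
Call a word *good* if it contains $\tau_1,\dots,\tau_{n-1}$ once each and in that order. A good word defines a tuple in $W^n$. Move the $W_{K_l}$-part of the $l$-th entry to the right across $\tau_l$, for $l=1,\dots,n-1$ in turn. This gives a normal form in $W^{K_1}\times\dots\times W^{K_{n-1}}\times W$, without increasing the total length.

The only braid moves involving $\tau_l$ are commutations with the reflections in $K_l$. So braid moves and cancellations preserve both goodness and the normal form. By Tits' word theorem [BB, Theorem 3.3.1], normal forms are reduced, and distinct normal forms give distinct elements.

It follows that $\theta$ is injective, that lengths add in $\theta(\mathbf w)$, and that the image of $\theta$ consists of the elements of $\tilde W^{K_n}$ that have a good word. For $v\in W$, the subword property shows that $v\le\theta(\mathbf w)$ if and only if $v\le w_1*\dots*w_n$.

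**Step 2: a cone over $Z$.** Under the adjoint action, $f_l$ generates an integrable highest weight $G$-module. Its highest weight $-\alpha_{\infty_l}$ vanishes on $\alpha_i^\vee$, for $i\in I$, exactly when $i\in K_l$. So
$$\mathcal N_l=\{t\operatorname{Ad}(h)f_l:t\ne0,\ h\in G\}$$
is the punctured cone over $G/P_l$. Put $\hat Z=\mathcal N_1\times\dots\times\mathcal N_{n-1}\times G/P_n$, with its projection $\operatorname{pr}:\hat Z\to Z$. Define
$$\Phi:\hat Z\to\tilde G/\tilde P,\qquad\Phi(\xi_1,\dots,\xi_{n-1},[\zeta])=[\exp(\xi_1)\cdots\exp(\xi_{n-1})\zeta].$$
For $g_l\in G$ and $t_l\ne0$, put $h_l=g_1\cdots g_l$. Let $\langle g,t\rangle\in\hat Z$ be the point with $\xi_l=t_l\operatorname{Ad}(h_l)f_l$ and last coordinate $h_nP_n$. Then
$$\Phi\langle g,t\rangle=g_1\,y_{\tau_1}(t_1)\,g_2\cdots y_{\tau_{n-1}}(t_{n-1})\,g_n\tilde P.\tag{6.1}$$

*The map $\Phi$ is injective.* Fix coset representatives for $G/P_l$ in $\bigsqcup_{w\in W^{K_l}}B\dot wB$. Every point of $\hat Z$ is $\langle g,t\rangle$ with each $g_l$ such a representative. By Step 1 and (F1), the point (6.1) determines all its partial products modulo $\tilde B$. So it determines $g_1,t_1,g_2,\dots$ in turn.

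*The map $\Phi$ is continuous and semialgebraic.* Only finitely many types occur in a product of Schubert varieties. This follows by induction on $l$, since a product of two Bruhat double cosets is a finite union of such. Over a product of Schubert varieties, $\Phi$ therefore takes values in a single Schubert variety. Each of its graded components is polynomial.

The group $S=\mathbb R_{>0}^{n-1}$ acts on $\hat Z$ by scaling the $\xi_l$, and on $\mathbb P(\tilde V)$ through the grading. The map $\Phi$ is equivariant. Let $D\subset\mathbb P(\tilde V)$ be the open set of points $[x]$ whose components $x_0,x_{\epsilon_1},\dots,x_{\epsilon_{n-1}}$ are all nonzero.

*We have $\Phi(\hat Z)\subset D$.* The components in question are $\zeta$ and the $\xi_l\zeta$. Every weight vector of $V$ is killed by $e_l$ and has positive weight for $\alpha_{\infty_l}^\vee$. So $f_l$ is injective on $V$, and hence so is $\xi_l$.

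The actions of $S$ on $\hat Z$ and $D$ have the global slices $\{|\xi_l|=1\text{ for all }l\}$ and $\{|x_{\epsilon_l}|=|x_0|\text{ for all }l\}$. We identify the quotients by $S$ with these slices.

**Step 3: the cells.** Let $v\le w_1*\dots*w_n$. Concatenate fixed reduced words of the $w_l$ to form a word $\mathbf s$. For $\gamma\in\Gamma(v,\mathbf s)$, let $g_l$ be the product of the $\gamma_j$ in the $l$-th block. Put
$$\hat Z_{v,\mathbf w}=\{\langle g,t\rangle:\gamma\in\Gamma(v,\mathbf s),\ t\in S\},\qquad Z'_{v,\mathbf w}=\operatorname{pr}(\hat Z_{v,\mathbf w}).$$
By (4.4), the points of $Z'_{v,\mathbf w}$ have type $(v,\mathbf w)$. Such a point determines the cosets $h_lB$, and so determines $\gamma$ by (F1). Hence

$$\operatorname{pr}\text{ is injective on }\bigsqcup_{v,\mathbf w}\hat Z_{v,\mathbf w}/S.\tag{6.2}$$

We have $u/\tau_l=u$ for all $u\in W$. So (6.1) and Lemma 4.3, applied to $\tilde G$, give
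$$\Phi(\hat Z_{v,\mathbf w})=\tilde\Pi_{v,\theta(\mathbf w)}.\tag{6.3}$$

**Step 4: their closures.** Let $M$, $\hat M$ and $\tilde M$ be the closures of $Z'_{v,\mathbf w}$, $\hat Z_{v,\mathbf w}$ and $\tilde\Pi_{v,\theta(\mathbf w)}$ in $Z$, $\hat Z$ and $\tilde G/\tilde P$ respectively.

The space $\hat M/S$ is compact, being closed in a finite cover of a product of Schubert varieties. Therefore $\operatorname{pr}(\hat M)=M$. By (6.3) and the injectivity of $\Phi$, we also get
$$\hat M/S\cong(\tilde M\cap D)/S.$$

Consider a cell $\tilde\Pi_{a,b}\subset\tilde M$ that meets $D$. Its points have the form $[n\dot a\eta]$ with $n\in\tilde U^-$. Since $x_0\ne0$, the vector $\dot a\eta$ has degree $0$, so $a\in W$. Since $x_{\epsilon_l}\ne0$, Lemma 4.3 shows that $b$ involves $\tau_l$. As $b\le\theta(\mathbf w)$ and $b\in\tilde W^{K_n}$, Step 1 gives $b=\theta(\mathbf w')$ for some $\mathbf w'$.

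By Proposition 5.1 and (6.3), $\hat M$ is therefore a finite union of sets $\hat Z_{a,\mathbf w'}$. So $M$ is a finite union of sets $Z'_{a,\mathbf w'}$. By (6.2) and compactness, $\hat M/S\cong M$. Hence
$$M\times S\cong\tilde M\cap D,$$
and $Z'_{v,\mathbf w}\times S$ corresponds to $\tilde\Pi_{v,\theta(\mathbf w)}$.

By Proposition 5.1 and Lemma 2.1, $M$ is a compact manifold with interior $Z'_{v,\mathbf w}$. Its dimension is $d=\sum\ell(w_l)-\ell(v)$. The parametrization $\Gamma(v,\mathbf s)\to Z'_{v,\mathbf w}$ is a continuous semialgebraic bijection, so it is a homeomorphism by invariance of domain. Thus $\operatorname{int}M\cong\mathbb R^d$, and $M$ is a ball by Lemma 2.2.

**Step 5: identification with $Z_{\ge0}$.** Let $Z'$ be the union of all the sets $Z'_{v,\mathbf w}$. It is closed, by Step 4 and because each product of Schubert varieties meets only finitely many types.

The set whose closure defines $Z_{\ge0}$ is $\bigcup_{\mathbf w}Z'_{e,\mathbf w}$. To see this, for $l=1,\dots,n$ in turn, factor $g_l=g'g''$ with $g'\in U^-_{w_l,>0}$, $w_l\in W^{K_l}$ and $g''\in U^-_{\ge0}\cap P_l$. Absorb $g''$ into $g_{l+1}$, or discard it if $l=n$.

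Finally, Proposition 4.2 gives $\tilde\Pi_{v,\theta(\mathbf w)}\subset\overline{\tilde\Pi_{e,\theta(\mathbf w)}}$. By Step 4 this implies $Z'_{v,\mathbf w}\subset\overline{Z'_{e,\mathbf w}}$. Hence $Z'=Z_{\ge0}$. Comparing types gives $Z'_{v,\mathbf w}=Z_{v,\mathbf w}$, and no other types occur. This proves Theorem 1(1). ∎

## 7. $J$-Richardson varieties and two further consequences

*Proof of Theorem 1(3).* Let $Q$ be an interval in the $J$-twisted Bruhat order. Let $Y_{a,b}$ now denote the totally positive $J$-Richardson varieties with $a\le b$ in $Q$, and let $X$ be their union. Bao and He prove the following [BH1, §3 and Theorems A, B, D].

- $Q$ is finite and graded, $X$ is compact, and hypothesis (1) of Proposition 2.4 holds.
- Each $Y_{a,b}$ is a connected component of the real points of a $T$-stable finite-dimensional variety.
- $X\cap O_u=X_u$.
- There is a $T$-equivariant real algebraic isomorphism ${}^Jc_u$, from $O_u$ onto a product of opposite $J$-Schubert cells, that takes $Y_{a,b}$ onto $Y_{a,u}\times Y_{u,b}$ for $a\le u\le b$.

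So the strata are semialgebraic and $T_{>0}$-stable, and hypothesis (2) holds. The actions $\vartheta_u$ of §3 give hypothesis (3). Now apply Proposition 2.4. ∎

**Corollary 7.1.** *The totally nonnegative part of the wonderful compactification of a split adjoint semisimple group is PL regular.*

*Proof.* Each cell $C$ is $\cong\mathbb R^d$ for some $d$ [He]. He and Xie [HX2] show that $\overline C$ is a union of cells. They also cover the compactification by open sets $O$ with algebraic embeddings $\phi$ into a Kac–Moody flag variety, such that each cell meeting $O$ lies in $O$ and maps onto a cell $Y_{a,b}$ of §4.

If $\overline C$ meets $O$, then so does $C$. The set $\phi(\overline C\cap O)$ is then locally compact and dense in the ball $\overline{Y_{a,b}}$, so it is open in that ball. Thus $\overline C$ is a manifold with interior $C$, and Lemma 2.2 applies. ∎

Davis, Hersh and Miller [DHM] conjectured that the following fibers are regular CW complexes.

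**Corollary 7.2.** *For any word $(s_1,\dots,s_m)$, let $f(t)=y_{s_1}(t_1)\cdots y_{s_m}(t_m)$. Every fiber of $f:\mathbb R^m_{\ge0}\to U^-_{\ge0}$, partitioned according to the support of $t$, is PL regular.*

*Proof.* Let $F$ be the fiber over $p\in U^-_{w,>0}$. The supports that occur are the subwords with Demazure product $w$. Passing to such a subword, we may assume $s_1*\dots*s_m=w$. We must show that $F$ is a ball with interior $F\cap\mathbb R^m_{>0}$.

The set $F$ is compact, since $p$ determines the sum $\sum_{s_j=s}t_j$ for each $s$. Regard $f$ as a map from $\mathbb R^m$ to the Schubert variety of $w$. Near $F$ it is a smooth map into $C_w$.

For a reduced word, (3.1) and (F1) show that $f$ is a diffeomorphism from the positive orthant onto an open subset of $C_w$. Any word can be reduced by braid moves and moves $ss\to s$. On positive parameters, a braid move is a semialgebraic diffeomorphism. A move $ss\to s$ is the trivial open-interval bundle $(t,t')\mapsto t+t'$. Hence $f$ is a submersion on $\mathbb R^m_{>0}$, and $F\cap\mathbb R^m_{>0}\cong\mathbb R^{m-\ell(w)}$.

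The same argument applies to the support of any $t\in F$. So the restriction of $f$ to that coordinate subspace is already a submersion at $t$. By the semialgebraic implicit function theorem [BCR, §2.9], the coordinates vanishing at $t$ extend to a local coordinate system on $f^{-1}(p)\subset\mathbb R^m$. Thus $F$ is locally an orthant. It is therefore a manifold with interior $F\cap\mathbb R^m_{>0}$, and Lemma 2.2 applies. ∎
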